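# Compact manifolds with closed torsion and holonomy $G_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge4$ we construct a $G_2$-structure with closed, nonzero skew torsion on $(k-2)(S^2\times S^5)\,\#\,(3k-1)(S^3\times S^4)$ whose characteristic connection has holonomy exactly $G_2$. The construction also gives infinitely many simply connected compact 6-manifolds with closed, nonzero torsion and holonomy $SU(3)$, and infinitely many homotopy types of simply connected Bismut Hermitian–Einstein threefolds.

## 1. Introduction

A Riemannian metric $g$ and a 3-form $H$ define metric connections $\nabla^\pm=\nabla^g\pm\frac12H$ with torsion $\pm H$. If $dH=0$, their curvatures satisfy [Bi]
$$R^+(X,Y,Z,W)=R^-(Z,W,X,Y).\tag{1}$$
A $G_2$-structure $\varphi$ is *strong* if $\nabla^+\varphi=0$ for a closed 3-form $H$. Then $\nabla^+$ is its characteristic connection [FI], and by (1) the Hull connection $\nabla^-$ is a $G_2$-instanton. These structures are the analogues with flux of Joyce's torsion-free structures [J].

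Ivanov, Petkov and Ugarte [IPU, §5.4] proved that on a compact strong $G_2$-manifold, $\nabla^+$ is itself an instanton only if the torsion is parallel. That condition is very restrictive [MS]. Behind such rigidity theorems lies a basic existence question: *is there a compact strong $G_2$-manifold with $H\neq0$ and holonomy equal to $G_2$?*

### Previous results

- The compact homogeneous examples with $H\ne0$ are covered by $S^3\times T^4$ or $S^3\times S^3\times S^1$ [FMR]. Another standard example is $S^3\times K3$.
- A Hermitian metric is *Bismut Hermitian–Einstein* (BHE) if it is pluriclosed and its Bismut Ricci form vanishes. The product of a simply connected BHE threefold with a circle is a strong $G_2$-manifold. Compact non-Kähler BHE threefolds that are not Bismut-flat were found in [ALL, ALLR, PR]. The simply connected ones live on $S^3\times S^3$ and on the manifolds $N_4$, $N_6$ below.
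- Fino and Fowdar [FF] survey the subject and construct complete strong $G_2$-structures that are not local products. These are noncompact.

In every compact example with $H\neq0$ known to me, the restricted holonomy of the characteristic connection lies in $SU(2)$.

### New results

Write $aP$ for the connected sum of $a$ copies of $P$, and put
$$M_k=(k-2)(S^2\times S^5)\,\#\,(3k-1)(S^3\times S^4),\qquad N_k=(k-1)(S^2\times S^4)\,\#\,k(S^3\times S^3).$$

**Theorem A.** *For every $k\ge4$, the manifold $M_k$ carries a strong $G_2$-structure with $H\ne0$ and $\operatorname{Hol}(\nabla^+)=G_2$.*

**Theorem B.** *For every $k\ge4$, the manifold $N_k$ carries a metric and a closed 3-form $H\neq0$ such that $\operatorname{Hol}(\nabla^+)=SU(3)$ and $\nabla^-$ is the Bismut connection of a BHE structure.*

Grantcharov, Grantcharov and Poon [GGP] found pluriclosed metrics on the $N_k$, and different metrics with vanishing Bismut Ricci form. Theorem B gives metrics with both properties. It also answers a question of Streets [St, §1]: there are infinitely many topological types of compact BHE threefolds with free abelian, indeed trivial, fundamental group.

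**Corollary C.** *The structures of Theorem A have the following properties.*

1. *The Lee form is exact, $(d\varphi,*\varphi)$ is a nonzero constant, and $(g,H)$ is a steady gradient generalized Ricci soliton. With both gauge and tangent connections equal to $\nabla^-$, they solve the heterotic $G_2$ system for every $\alpha'$.*
2. *The Hull connection is a non-flat $G_2$-instanton. The characteristic connection is not a $G_2$-instanton.*
3. *The product $S^1\times M_k$ is a strong $Spin(7)$-manifold with holonomy $G_2$. This is the largest holonomy possible for a compact strong $Spin(7)$-manifold with $H\ne0$.*

### Method

We use a known torus-bundle ansatz over a Kähler orbifold surface $B$ [DGK, ABLS], which reduces the holonomy of $\nabla^-$ to $SU(2)$. We then study the *other* connection. By (1), $\nabla^+$ is Hermitian Yang–Mills, an observation exploited in [GJS], so its parallel spinors are the holomorphic ones.

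The main new step is Theorem 3.1. A holomorphic spinor exists when the curvature classes of the torus bundle match the periods of a meromorphic 2-form with a double pole along a rational curve. Compactified deformations of the $D_k$ singularity carry such forms (§4). We solve the Kähler equation on one of these surfaces by gluing (§5), bound the holonomy from below (§6), and then deform the complex structure (§7).

A crepant desingularization theorem for this equation is proved in [ALLR]. We give a direct argument for our case, because we need explicit estimates and invertibility of the linearization.

**Conventions.** Orbifolds have isolated singularities, and all objects on them are understood in the orbifold sense. We use $d^c=i(\bar\partial-\partial)$ and $\omega=g_\omega(J\cdot,\cdot)$. On a surface, $F\wedge\omega=(\Lambda_\omega F)\,\omega^2/2$ and $\Delta=\Lambda_\omega dd^c$. The Ricci form of a volume form $\mu$ is $-\frac12dd^c\log(\mu/\omega_{\rm Eucl}^2)$ in holomorphic coordinates.

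## 2. The ansatz

Let $(B,\omega)$ be a compact Kähler orbifold surface with Ricci form $\rho$, and put $\sigma=\Lambda_\omega\rho$. Let $G$ be a closed complex $(1,1)$-form. We call $(\omega,G)$ a *solution* if
$$\sigma>0,\qquad G\wedge\omega=0,\qquad dd^c\sigma\wedge\omega=\rho^2+G\wedge\bar G.\tag{2}$$
Given a solution, set
$$F_1=\rho,\qquad F_2+iF_3=G,\qquad h=\sigma g_\omega,\qquad H_B=d^c(\sigma\omega),$$
with $F_a$ real. Then $dH_B=\sum F_a^2$.

Let $V=TB\oplus\mathbb R^3$, with the metric $h$ on $TB$ and an orthonormal basis $\xi_1,\xi_2,\xi_3$ of $\mathbb R^3$. Define a metric connection $D$ on $V$ by
$$D_XY=\nabla^h_XY+\tfrac12H_B(X,Y,\cdot)^\sharp-\sum_aF_a(X,Y)\xi_a,\qquad D_X\xi_a=F_a(X,\cdot)^\sharp,\tag{3}$$
where $\sharp$ refers to $h$.

A *total space* is a 7-manifold $M$ with a submersion to $B$ and 1-forms $\eta_1,\eta_2,\eta_3$ that form a coframe on the fibres and satisfy $d\eta_a=F_a$. Total spaces always exist locally. On a total space put
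$$g=h+\sum\eta_a^2,\qquad H=H_B-\sum\eta_a\wedge F_a.\tag{4}$$
Then $dH=0$. We identify $TM$ with the pullback of $V$, so that $(\xi_a)$ is the vertical frame dual to $(\eta_a)$.

**Lemma 2.1.** *The connection $\nabla^+$ is the pullback of $D$. The connection $\nabla^-$ preserves the $\xi_a$ and the horizontal complex structure, and its restricted holonomy lies in $SU(2)$. The curvature of $D$ is a primitive $(1,1)$-form.*

*Proof.* Each $\xi_a$ is Killing and $\xi_a\lrcorner H=-d\eta_a$. Hence $\nabla^-\xi_a=0$ and $\nabla^+_X\xi_a=F_a(X,\cdot)^\sharp$. Let $X,Y$ be horizontal lifts of vector fields. Using $\nabla^+_UW-\nabla^-_WU=[U,W]$, we get
$$\nabla^+_{\xi_a}Y=0,\qquad \nabla^-_{\xi_a}Y=F_a(Y,\cdot)^\sharp.$$
Also $\nabla^g_XY=\nabla^h_XY-\frac12\sum F_a(X,Y)\xi_a$. This proves the first assertion and shows that $\nabla^-_XY=\nabla^b_XY$, where $\nabla^b=\nabla^h-\frac12H_B$.

For holomorphic coordinate fields $X,Y,Z$ on $B$, the Koszul formula gives
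$$\begin{aligned}
2h(\nabla^h_{\bar Z}X,Y)&=Xh(Y,\bar Z)-Yh(X,\bar Z)=H_B(\bar Z,X,Y),\\
2h(\nabla^h_{\bar Z}X,\bar Y)&=\bar Zh(X,\bar Y)-\bar Yh(X,\bar Z)=-H_B(\bar Z,X,\bar Y),\\
2h(\nabla^h_{\bar Z}\bar X,\bar Y)&=0=H_B(\bar Z,\bar X,\bar Y).
\end{aligned}\tag{5}$$
Thus $\nabla^b$ preserves $J$. So does $\nabla^-$, because the $F_a$ have type $(1,1)$. Since $g_\omega$ is Kähler,
$$h(\nabla^b_{\bar Z}X,\bar Y)=(\bar Z\sigma)g_\omega(X,\bar Y)-(\bar Y\sigma)g_\omega(X,\bar Z).$$
Taking the trace, a holomorphic frame $e$ of $K_B^{-1}$ satisfies $(\nabla^b)^{0,1}(\sigma^{-1}e)=0$. Moreover $|\sigma^{-1}e|_h=|e|_{g_\omega}$. Hence $\nabla^b$ has curvature $-i\rho$ on $K_B^{-1}$.

The vertical part of $\nabla^-$ adds $i\sum(\Lambda_{\sigma\omega}F_a)\eta_a=i\eta_1$ to this connection. The total curvature is $-i\rho+i\,d\eta_1=0$, so the restricted holonomy lies in $SU(2)$. Since $\mathfrak{su}(2)$ is the space of horizontal primitive $(1,1)$-forms, the last assertion follows from (1). ∎

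In particular $D^{0,1}$ is a holomorphic structure on $V_{\mathbb C}$. Use $h$ to write $V_{\mathbb C}=T^{1,0}\oplus\mathbb C^3\oplus\Lambda^{1,0}$. For sections $X$ of $T^{1,0}$ and $\alpha$ of $\Lambda^{1,0}$, equations (3) and (5) give
$$\begin{aligned}
D_{\bar Z}X&=\bar\partial_{\bar Z}X-\textstyle\sum_aF_a(\bar Z,X)\xi_a+H_B(\bar Z,X,\cdot)^{1,0},\\
D_{\bar Z}\xi_a&=F_a(\bar Z,\cdot),\qquad D_{\bar Z}\alpha=\bar\partial_{\bar Z}\alpha.
\end{aligned}\tag{6}$$

## 3. A period criterion for a parallel spinor

**Theorem 3.1.** *Let $(\omega,G)$ be a solution on $B$, with $b_1(B)=0$. Suppose that $K_B^{-1}=L^2$ and that $s\in H^0(B,L)$ vanishes transversely along a nonempty connected curve $C$ with $b_1(C)=0$. Let $\Omega=s^{-2}$, a holomorphic 2-form on $B\setminus C$. If*
$$[G]|_{B\setminus C}=c\,[\Omega]\quad\text{in }H^2(B\setminus C;\mathbb C)\tag{7}$$
*for some $c\in\mathbb C$, then $(V,D)$ has a nonzero parallel spinor. Hence on any total space $\nabla^+$ preserves a $G_2$-structure with metric $g$.*

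*Proof.* **Step 1: the $L$-valued $(1,1)$-forms $s\rho$ and $sG$ are $\bar\partial$-exact.**

The Chern curvature of $L$ is $-\frac i2\rho$. Therefore $\bar\partial(\nabla^{1,0}s)=-\frac i2s\rho$, which proves the claim for $s\rho$.

Near $C$ choose coordinates with $C=\{w=0\}$. Up to a holomorphic form,
$$\Omega=\big(a_0(z)w^{-2}+a_1(z)w^{-1}\big)dz\wedge dw=d\Big(\frac{a_0\,dz+A_1\,dw}{w}\Big),\qquad A_1'=a_1.$$
So $B$ has a finite open cover on which $\Omega=d\alpha_i$ with $s\alpha_i$ holomorphic. At orbifold points we average over the local group, here and in the correction below.

A closed meromorphic 1-form with a simple pole along $w=0$ is a locally constant multiple of $dw/w$ plus a holomorphic form. The residues of $\alpha_i-\alpha_j$ thus form a Čech cocycle on $C$ with values in $\mathbb C$. It is a coboundary because $b_1(C)=0$. After subtracting constant multiples of $dw/w$ from the $\alpha_i$, we may assume that all $\alpha_i-\alpha_j$ are holomorphic.

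Put $\alpha=\sum\chi_i\alpha_i$ for a partition of unity $(\chi_i)$. Then $s\alpha$ is smooth, and
$$\Xi=\Omega-d\alpha=d(\alpha_j-\alpha)$$
extends to a smooth closed 2-form on $B$. It satisfies $\Xi^{0,2}=0$ and $s\,\Xi^{1,1}=-\bar\partial(s\alpha)$.

By the Gysin sequence, the kernel of $H^2(B;\mathbb C)\to H^2(B\setminus C;\mathbb C)$ is spanned by $c_1(L)$, hence by $[\rho]$. So (7) gives
$$G=c\,\Xi+c'\rho+d\beta$$
for some constant $c'$ and 1-form $\beta$. Comparing types gives $\bar\partial\beta^{0,1}=0$. Since $H^{0,1}(B)=0$, we can subtract an exact form from $\beta$ to make it of type $(1,0)$. Then $G=c\,\Xi^{1,1}+c'\rho+\bar\partial\beta$, so $sG$ is $\bar\partial$-exact.

**Step 2: a holomorphic spinor.**

The square root $L$ defines a spin structure on $V$, with complex spinor bundle
$$S=S_0\oplus S_1\oplus S_2,\qquad S_p=L\otimes\Lambda^{p,0}\otimes\mathbb C^2.$$
We use the convention $v\cdot v=\langle v,v\rangle$. Then $X\in T^{1,0}$, $\alpha\in\Lambda^{1,0}$ and $\xi_a$ act on $S_p$ by $\sqrt2\,X\lrcorner$, $\sqrt2\,\alpha\wedge$ and $(-1)^p\tau_a$ respectively, where
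$$\tau_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \tau_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \tau_3=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.$$

The diagonal terms of (6) come from the Chern connection of $h$ and induce the usual $\bar\partial$ on $S$. The spin lift of (6) is therefore, on $S_p$,
$$D_{\bar Z}=\bar\partial_{\bar Z}+\frac{(-1)^p}{\sqrt2}\sum_aF_a(\bar Z,\cdot)\wedge\tau_a-H_B(\bar Z,\cdot,\cdot)^{2,0}\wedge.\tag{8}$$
Indeed, the last two terms lie in $\Lambda^2V_{\mathbb C}$, and their commutators with Clifford multiplication are the off-diagonal terms of (6).

By Lemma 2.1, (8) is a holomorphic structure on $S$. It has $S_2=L^{-1}\otimes\mathbb C^2$ as a holomorphic subbundle. Let $e_1,e_2$ be the standard basis of $\mathbb C^2$. A section $s\otimes e_1+\psi_1$ of $S/S_2$, with $\psi_1\in\Gamma(S_1)$, is holomorphic exactly when
$$\bar\partial\psi_1=-\tfrac1{\sqrt2}\,(s\rho\otimes e_1+sG\otimes e_2).$$
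Step 1 solves this equation.

The obstruction to lifting this section to a holomorphic section of $S$ lies in $H^1(B,L^{-1})\otimes\mathbb C^2$. This group vanishes by the sequence $0\to L^{-1}\to\mathcal O_B\to\mathcal O_C\to0$, since $C$ is connected and $H^1(\mathcal O_B)=0$. Thus $S$ has a holomorphic section $\psi\neq0$.

**Step 3: the spinor is parallel.**

The curvature of the unitary connection $D$ on $S$ is primitive of type $(1,1)$. The Kähler identities for $\omega$ give $\|D^{1,0}\psi\|_{L^2}=\|D^{0,1}\psi\|_{L^2}=0$. The spin representation in dimension seven is real, so the real or imaginary part of $\psi$ is a nonzero real parallel spinor. Its stabilizer is $G_2$. ∎

## 4. The surfaces

Fix $k\ge4$ and put $n=k-2$. For $t\in\mathbb C^k$ consider the polynomial
$$f_t(x,y,z)=x^2+\frac{(zy+t_1\cdots t_k)^2-\prod_j(z+t_j^2)}{z}.$$
It is homogeneous when $x,y,z,t_j$ have weights $k-1,\,k-2,\,2,\,1$. This is the versal deformation of the $D_k$ singularity, pulled back to the Cartan subalgebra. We use two classical facts.

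**(a)** [Sl, KM] The family has a $\mathbb C^*$-equivariant simultaneous resolution $\mathcal U\to\{f=0\}$. This map is proper. The projection $p:\mathcal U\to\mathbb C^k$ is a topologically trivial holomorphic submersion, and its fibre $U_t$ is the minimal resolution of $\{f_t=0\}$. The surface $U_0$ retracts onto its exceptional set $E$, a tree of $k$ rational curves.

**(b)** [Kr; Na, §3] The form $dy\wedge dz/x$ extends to a nowhere vanishing relative holomorphic 2-form $\Omega_t$ of weight one. The period map
$$\mathbb C^k\to H^2(U_0;\mathbb C),\qquad t\mapsto[\Omega_t],$$
is a linear isomorphism.

We compactify $U_t$ by a curve at infinity, as in [Kr]. Put
$$W_t=\{(q,w)\in\mathcal U\times\mathbb C:\ p(q)=wt\}\setminus(E\times\{0\}),$$
give $w$ weight one, and set
$$\Sigma_t=W_t/\mathbb R_{>0},\qquad B_t=W_t/\mathbb C^*.$$
Since $p$ is a submersion, $W_t$ is a smooth threefold and $w$ is a submersion on it. By properness and positivity of the weights, the $\Sigma_t$ are the fibres of a proper $S^1$-invariant submersion onto $\mathbb C^k$. They are therefore equivariantly diffeomorphic. The $S^1$-action has finite stabilizers and is free where $w\ne0$ or $xy\neq0$. So the $B_t$ form a smoothly trivial family of compact complex orbifold surfaces with isolated singularities.

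Functions of weight one on $W_t$ are the sections of a line bundle $L\to B_t$. The section $s=w$ vanishes transversely along $C=(U_0\setminus E)/\mathbb C^*$, which is topologically a 2-sphere, and $B_t\setminus C=U_t$. The volume form $dw\wedge\Omega$ on $W_t$ has weight two. Contracting it with the Euler field gives an isomorphism $K_{B_t}^{-1}\cong L^2$ under which $\Omega_t=s^{-2}$.

**Lemma 4.1.** *We have $\Sigma_t\cong k(S^2\times S^3)$ and $b_1(B_t)=0$. Pullback and restriction give isomorphisms*
$$H^2(\Sigma_t;\mathbb Q)\cong H^2(B_t;\mathbb Q)/\mathbb Q\,c_1(L)\cong H^2(U_t;\mathbb Q).\tag{9}$$

*Proof.* The manifold $\Sigma_0\times\mathbb R\cong W_0$ is obtained from $U_0\times\mathbb C$ by removing a subvariety of real codimension four. It is therefore simply connected with $H_2=\mathbb Z^k$. It is spin because its canonical bundle is trivial. Smale's classification [Sm] identifies $\Sigma_0$, and hence every $\Sigma_t$. The other claims follow from the Gysin sequences of $\Sigma_t\to B_t$ and $C\subset B_t$. ∎

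Let $\Gamma\subset SO(3)$ be the dihedral group of order $2n$. Let it act diagonally on $S^2\times S^2=\mathbb P^1\times\mathbb P^1$, and let $Q$ be the quotient orbifold. Away from the diagonal, $Q$ has three singular points $p_1,p_2,p_3$, the images of the points $(v,-v)$ with $v$ on a rotation axis of $\Gamma$. Rotations about $v$ act on the tangent space there with weights $(1,-1)$. So the singularities have types $A_{n-1},A_1,A_1$.

**Lemma 4.2.** *For $t_*=(1,\dots,1,0,0)$, the orbifold $B_*=B_{t_*}$ is obtained from $Q$ by minimally resolving $p_1,p_2,p_3$. It has no nonzero holomorphic vector field.*

*Proof.* Realize $\mathbb P^1\times\mathbb P^1$ as the quadric $ab=c^2+w^2$, with diagonal $w=0$. The group $\Gamma$ fixes $w$ and is generated by
$$(a,b,c)\mapsto(e^{2\pi i/n}a,\,e^{-2\pi i/n}b,\,c),\qquad (a,b,c)\mapsto(b,a,-c).$$
The invariant ring of the cone is generated by $w$ and
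$$x=\tfrac i2c(a^n-b^n),\qquad y=\tfrac12(a^n+b^n),\qquad z=c^2.$$
The relation is $x^2+zy^2=z(z+w^2)^n$, which is $f_{wt_*}=0$.

The group acts freely on the punctured cone near $w=0$, because a rotation axis is not a null line. Hence $B_*$ and $Q$ agree as orbifolds near $C$. Away from $C$, (a) gives the minimal resolution.

By Hartogs' theorem, a holomorphic vector field on $B_*$ gives a $\Gamma$-invariant element of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. This element is zero, since $\Gamma$ fixes no nonzero vector of $\mathbb R^3$. ∎

## 5. A solution on $B_*$

Let $\omega_1,\omega_2$ be the area forms of the two unit spheres. Then $\omega_Q=\omega_1+\omega_2$ and $G_Q=\omega_1-\omega_2$ solve (2) on $Q$, with $\rho=\omega_Q$ and $\sigma=2$. We transfer this solution to $B_*$. In estimates, $C$ denotes constants independent of the small parameter $\varepsilon$.

### 5.1. Background forms

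Near $p_j$ choose stereographic coordinates $(z_1,z_2)$ in which the local group lies in $SU(2)$ and
$$\omega_i=dd^c\Phi_i,\qquad\Phi_i=\log(1+|z_i|^2/4).$$
Put $r=|z|$ and $\Phi=\Phi_1+\Phi_2$. Then $\Phi=r^2/4+O(r^4)$ and $\omega_Q^2=e^{-2\Phi}\omega_{\rm Eucl}^2$. Fix $r_0$ so that the three neighbourhoods $\{r\le2r_0\}$ are disjoint coordinate balls.

The minimal resolution of each singularity carries an ALE Kähler form with $\omega_{\rm ALE}^2=\omega_{\rm Eucl}^2$. After scaling, for $r\ge1$,
$$\omega_{\rm ALE}=dd^c(r^2/4+\Psi),\qquad |\nabla^m\Psi|\le C_mr^{-2-m};$$
see [Kr] and [J, Theorem 8.2.3]. Its holonomy is $SU(2)$.

Let $\chi$ be a smooth cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and write $\chi_\varepsilon=\chi(r/\varepsilon)$. On $\varepsilon\le r\le2r_0$ set
$$\omega_\varepsilon=dd^c\Big(\frac{r^2}4+\chi_\varepsilon\Big(\Phi-\frac{r^2}4\Big)+\big(1-\chi(r/r_0)\big)\,\varepsilon^2\Psi(z/\varepsilon)\Big).$$
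Extend it by $\omega_Q$ outside, and inside by $\varepsilon^2\omega_{\rm ALE}$ in the coordinate $z/\varepsilon$. On the same neighbourhoods set
$$\mu_\varepsilon=e^{-2\chi_\varepsilon\Phi}\omega_{\rm Eucl}^2,\qquad \rho_\varepsilon=dd^c(\chi_\varepsilon\Phi),\qquad G_\varepsilon=dd^c\big(\chi_\varepsilon(\Phi_1-\Phi_2)\big),$$
and extend these by $\omega_Q^2$, $\omega_Q$ and $G_Q$. The resolution is crepant, so $\mu_\varepsilon$ is a volume form on $B_*$. Its Ricci form is $\rho_\varepsilon$.

Let $r_\varepsilon=\max(\varepsilon,r)$ where $r\le r_0$, and $r_\varepsilon=r_0$ elsewhere. For a tensor $T$, the notation $T=O(b)$ means $|\nabla^mT|\le C_mb\,r_\varepsilon^{-m}$ for all $m$. By construction
$$\omega_\varepsilon-\varepsilon^2\omega_{\rm ALE}=O(r_\varepsilon^2)\ \ (r\le r_0),\qquad \omega_\varepsilon-\omega_Q=O(\varepsilon^4r_\varepsilon^{-4})\ \ (r\ge2\varepsilon).\tag{10}$$
Use the first estimate for $r\le\varepsilon^{2/3}$ and the second elsewhere. It follows that $\omega_\varepsilon$ is Kähler and that
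$$1-\mu_\varepsilon/\omega_\varepsilon^2=O(\varepsilon^3r_\varepsilon^{-5/2}).\tag{11}$$

The forms $\rho_\varepsilon$ and $G_\varepsilon$ are $O(1)$, and their classes are the pullbacks of $[\omega_Q]$ and $[G_Q]$. The class $[\omega_\varepsilon]$ differs from the pullback of $[\omega_Q]$ by a combination of exceptional curves. Hence
$$[G_\varepsilon]\cdot[\omega_\varepsilon]=0,\qquad [\rho_\varepsilon]^2=-[G_\varepsilon]^2>0.\tag{12}$$

### 5.2. The Laplacian

Small balls of fixed radius about $q$ in the metric $r_\varepsilon(q)^{-2}g_{\omega_\varepsilon}$ have uniformly bounded geometry. Let $\|v\|_{\ell,\beta}$ be the supremum over $q$ of $r_\varepsilon(q)^{-\beta}$ times the $C^{\ell,1/2}$ norm of $v$ on this ball. Call the resulting space $C^\ell_\beta$.

Let $\langle v\rangle$ be the mean of $v$ with respect to $\nu=\omega_\varepsilon^2/2$, and put $Av=\Delta_{\omega_\varepsilon}v+\langle v\rangle$. The following estimate is standard.

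**Lemma 5.1.** *For $-2<\beta<0$ and $\ell\geq0$, the operator $A:C^{\ell+2}_\beta\to C^\ell_{\beta-2}$ has a uniformly bounded inverse.*

*Proof.* The operator is invertible for each $\varepsilon$. If the bound fails, Schauder estimates give a sequence with $\varepsilon\to0$, $\sup r_\varepsilon^{-\beta}|v|=1$ and $\|Av\|_{\ell,\beta-2}\to0$. Since $\beta-2>-4$, we have $\langle v\rangle=\langle Av\rangle\to0$.

Rescale at points where the supremum is attained. A subsequence converges to a nonzero harmonic function bounded by $Cr^\beta$ on one of three spaces: $Q\setminus\{p_j\}$, a punctured flat cone, or an ALE space. In the first two cases the singularities are removable, since $\beta>-2$. In the first case the limit is then constant with mean zero. In the other two it decays at infinity and vanishes by the maximum principle. Each case is a contradiction. ∎

### 5.3. The system

We write (2) as a second-order system. The unknown is $\mathbf x=(\phi,u,\gamma,\sigma)$, with $\gamma$ complex and the other functions real. Put
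$$\omega=\omega_\varepsilon+dd^c\phi,\qquad\rho=\rho_\varepsilon-dd^cu,\qquad G=G_\varepsilon+dd^c\gamma,$$
and define $\mathcal E=(\mathcal E_1,\dots,\mathcal E_4)$ by
$$\begin{aligned}
\mathcal E_1&=(\omega^2-e^{2u}\mu_\varepsilon)/(2\nu),\\
\mathcal E_2&=(\sigma\omega^2/2-\rho\wedge\omega)/\nu,\\
\mathcal E_3&=G\wedge\omega/\nu+\langle\gamma\rangle,\\
\mathcal E_4&=(dd^c\sigma\wedge\omega-\rho^2-G\wedge\bar G)/\nu+\langle\phi\rangle.
\end{aligned}$$
We regard $\mathcal E$ as a map $C^4_{-1/2}\to C^2_{-5/2}$.

Suppose $\mathcal E=0$, $\omega>0$ and $\sigma>0$. The first two equations say that $\rho$ is the Ricci form of $\omega$ and that $\sigma=\Lambda_\omega\rho$. Integrating the last two and using (12) gives $\langle\gamma\rangle=\langle\phi\rangle=0$. Thus (2) holds. Elliptic regularity, applied repeatedly to $\phi,u,\gamma,\sigma$ in this order, shows that the solution is smooth.

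**Proposition 5.2.** *For small $\varepsilon$, the map $\mathcal E$ has a zero at which its derivative is invertible. This zero is a solution of (2) and satisfies, with two derivatives,*
$$\begin{gathered}
\omega-\omega_\varepsilon=O(\varepsilon^3r_\varepsilon^{-5/2}),\qquad \sigma-2=O(\varepsilon^3r_\varepsilon^{-1}),\\
\rho-\rho_\varepsilon=O(\varepsilon^3r_\varepsilon^{-3}),\qquad G-G_\varepsilon=O(\varepsilon^3r_\varepsilon^{-3}).
\end{gathered}\tag{13}$$

*Proof.* **Step 1: an approximate solution.**

By (10), the functions $2-\Lambda_{\omega_\varepsilon}\rho_\varepsilon$ and $\Lambda_{\omega_\varepsilon}G_\varepsilon$ are $O(\varepsilon^4r_\varepsilon^{-4})$, hence $O(\varepsilon^3r_\varepsilon^{-3})$. Define
$$u_1=-A^{-1}(2-\Lambda_{\omega_\varepsilon}\rho_\varepsilon),\qquad\gamma_1=-A^{-1}\Lambda_{\omega_\varepsilon}G_\varepsilon.$$
Lemma 5.1 with $\beta=-1$ shows that both are $O(\varepsilon^3r_\varepsilon^{-1})$.

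The form $\rho_\varepsilon^2+G_\varepsilon^2$ is $O(1)$ and is supported in $r\le2\varepsilon$. Therefore
$$\sigma_1=A^{-1}\Big(\big[(\rho_\varepsilon-dd^cu_1)^2+(G_\varepsilon+dd^c\gamma_1)^2\big]/\nu\Big)$$
is also $O(\varepsilon^3r_\varepsilon^{-1})$. At $\mathbf x_1=(0,u_1,\gamma_1,2+\sigma_1)$ we have
$$\mathcal E(\mathbf x_1)=\big(1-e^{2u_1}\mu_\varepsilon/\omega_\varepsilon^2,\ \ \sigma_1-\langle u_1\rangle,\ \ 0,\ \ -\langle\sigma_1\rangle\big).$$
With (11), this gives
$$\|\mathcal E(\mathbf x_1)\|_{2,-5/2}\le C\varepsilon^3.\tag{14}$$

**Step 2: the linearization on $Q$.**

Let $\Delta_1,\Delta_2$ be the Laplacians of the two spheres and $\Delta=\Delta_1+\Delta_2$. At $(\omega_Q,G_Q)$ the linearized system is
$$\begin{aligned}
\Delta\dot\phi-2\dot u&=0,\\
\Delta\dot u+\Delta\dot\phi+\dot\sigma&=0,\\
\Delta\dot\gamma+(\Delta_2-\Delta_1)\dot\phi+\langle\dot\gamma\rangle&=0,\\
\Delta\dot\sigma+2\Delta\dot u-2(\Delta_2-\Delta_1)\operatorname{Re}\dot\gamma+\langle\dot\phi\rangle&=0.
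\end{aligned}\tag{15}$$
We claim that it has no nonzero $\Gamma$-invariant distributional solution on $S^2\times S^2$.

Expand in joint eigenfunctions, with $\Delta_i=-\lambda_i$ and $\lambda_i\in\{0,2,6,\dots\}$. Put $m=\lambda_1+\lambda_2$. For $m=0$ all four components vanish. For $m>0$ the first three equations give
$$\dot u=-\frac m2\dot\phi,\qquad\dot\sigma=\Big(m-\frac{m^2}2\Big)\dot\phi,\qquad\dot\gamma=\frac{\lambda_1-\lambda_2}m\dot\phi.$$
The fourth becomes
$$\big(m^4-4(\lambda_1-\lambda_2)^2\big)\dot\phi=0.$$
The coefficient is positive for $m>2$. The eigenspace $m=2$ is $\mathbb R^3\oplus\mathbb R^3$, which has no nonzero $\Gamma$-invariant vector. This proves the claim.

**Step 3: $P=d\mathcal E_{\mathbf x_1}$ has a uniformly bounded inverse.**

In the order $(\phi,u,\gamma,\sigma)$, write $P=P'+P''$. The operator $P'$ is lower triangular with diagonal entries $A$. Its other entries are built from maps $v\mapsto\vartheta\wedge dd^cv/\nu$ with $\vartheta=O(1)$. By Lemma 5.1, $P'$ has a uniformly bounded inverse.

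The operator $P''$ consists of multiplications by $O(1)$ functions and of means. It is uniformly bounded on $C^2_{-5/2}$. Thus $P$ has index zero and
$$\|\mathbf y\|_{4,-1/2}\le C\big(\|P\mathbf y\|_{2,-5/2}+\|\mathbf y\|_{2,-5/2}\big).\tag{16}$$

Suppose that $\|\mathbf y\|_{4,-1/2}=1$ and $\|P\mathbf y\|_{2,-5/2}\to0$ along a sequence $\varepsilon\to0$. The region $r_\varepsilon\le\delta$ contributes at most $C\delta^2$ to the last norm in (16). For small fixed $\delta$, the $C^{2,1/2}$ norm of $\mathbf y$ on $r_\varepsilon\ge\delta/2$ is therefore bounded below.

By Arzelà–Ascoli, a subsequence converges to a nonzero solution of (15) on $Q\setminus\{p_j\}$, with $|\mathbf y|\le Cr^{-1/2}$ and $|\nabla\mathbf y|\le Cr^{-3/2}$. The means converge by dominated convergence. Boundary terms on small spheres about the $p_j$ are bounded by $Cr^{3/2}$, so the lift to $S^2\times S^2$ solves (15) distributionally. This contradicts Step 2.

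**Step 4: contraction.**

Write $\mathcal E(\mathbf x_1+\mathbf y)=\mathcal E(\mathbf x_1)+P\mathbf y+\mathcal N(\mathbf y)$. The components of $\mathbf y$ and $dd^c\mathbf y$ have norm at most $C\|\mathbf y\|_{4,-1/2}$ in $C^2_{-5/2}$, and at most $C\varepsilon^{-5/2}\|\mathbf y\|_{4,-1/2}$ in $C^2_0$. The map $\mathcal E$ is polynomial apart from the factor $e^{2u}$. So on the ball of radius $\varepsilon^{5/2}$,
$$\|\mathcal N(\mathbf y)-\mathcal N(\mathbf y')\|_{2,-5/2}\le C\varepsilon^{-5/2}\big(\|\mathbf y\|+\|\mathbf y'\|\big)\|\mathbf y-\mathbf y'\|,$$
with the norms on the right taken in $C^4_{-1/2}$.

By (14), the map $\mathbf y\mapsto-P^{-1}(\mathcal E(\mathbf x_1)+\mathcal N(\mathbf y))$ is a contraction of a ball of radius $C'\varepsilon^3$. Its fixed point gives a zero of $\mathcal E$ satisfying (13). In particular $\omega>0$ and $\sigma>0$. The derivative at this zero differs from $P$ by at most $C\varepsilon^{1/2}$ in norm, so it is invertible. ∎

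## 6. A lower bound for the holonomy

By the Ambrose–Singer theorem, a holonomy algebra is spanned by finitely many parallel transports of curvature operators. This gives a semicontinuity principle:

**(S)** *If connections converge in $C^1_{\rm loc}$, every element of the holonomy algebra of the limit is a limit of elements of their holonomy algebras.*

**Proposition 6.1.** *For small $\varepsilon$, the connection $D^\varepsilon$ given by Proposition 5.2 has holonomy algebra of dimension at least $8$.*

*Proof.* **The model.** Let $D^Q$ be the connection (3) for $(\omega_Q,G_Q)$ on $S^2\times S^2$. Put $\xi_\pm=(\xi_1\pm\xi_2)/\sqrt2$. Then $V$ splits into parallel subbundles
$$(TS^2\oplus\mathbb R\xi_+)\oplus(TS^2\oplus\mathbb R\xi_-)\oplus\mathbb R\xi_3,$$
and $D^Q_X\xi_\pm=JX/\sqrt2$ for $X$ tangent to the corresponding factor. After applying $J^{-1}$ to $TS^2$, these are the Gauss–Weingarten equations of the sphere of radius $\sqrt2$ in $\mathbb R^3$. So $D^Q$ is flat. As a representation of the diagonal $SO(3)$, its space of parallel sections is
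$$\mathbb R^3\oplus\mathbb R^3\oplus\mathbb R=(\mathbb R^3\otimes\mathbb C)\oplus\mathbb R.$$

Let $v$ be a unit vector on an axis of $\Gamma$, and let $\tilde p=(v,-v)$. Evaluation at $\tilde p$ is an isometry from this space onto $V_{\tilde p}$, equivariant for rotations about $v$. It therefore identifies $v^\perp\otimes\mathbb C$ with $T_{\tilde p}$.

Both $\mathfrak{su}(v^\perp\otimes\mathbb C)$ and $\mathfrak{su}(T_{\tilde p},J)$ are simple ideals of $\mathfrak{so}(4)$. Both contain the infinitesimal rotation about $v$, the second because the weights are $(1,-1)$. Hence
$$\mathfrak{su}(T_{\tilde p},J)=\mathfrak{su}(v^\perp\otimes\mathbb C).\tag{17}$$

**The limit.** Fix a regular base point of $Q$ and a lift of it to $S^2\times S^2$. If the proposition fails, then along some sequence $\varepsilon\to0$ the holonomy algebras at the base point converge in a Grassmannian to a Lie algebra $\mathfrak l$ of dimension at most $7$. We show that $\mathfrak l$ contains (17).

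Join the lifted base point to $\tilde p$ by a path that avoids the other fixed points and ends radially. By (3), (10) and (13), outside $\{r<2\varepsilon\}$ we have
$$|D^\varepsilon-D^Q|\le C\big(\varepsilon^4r_\varepsilon^{-5}+\varepsilon^3r_\varepsilon^{-7/2}\big).$$
For fixed $R\ge2$, the two parallel transports from the base point to the point $r=R\varepsilon$ of the path therefore differ by at most $C(R^{-4}+\varepsilon^{1/2})$.

Now use the coordinate $\zeta=z/\varepsilon$ on the ALE space, and identify $\partial_{z_i}\in V$ with $\partial_{\zeta_i}$. By (10) and (13), $\varepsilon^{-2}h\to2g_{\rm ALE}$ in $C^2_{\rm loc}$. The terms of (3) involving $F_a$ and $H_B$ become $O(\varepsilon)$ in $C^1_{\rm loc}$. Hence $D^\varepsilon$ converges in $C^1_{\rm loc}$ to the sum of the ALE Levi-Civita connection and the trivial connection on $\mathbb R^3$.

By (S), each element of the ALE holonomy algebra at $|\zeta|=R$ is a limit of elements of the holonomy algebras of $D^\varepsilon$. As $R\to\infty$, that ALE algebra tends to $\mathfrak{su}(T_{\tilde p},J)$ in the coordinate frame. Transport these elements to the base point, let $\varepsilon\to0$, and then let $R\to\infty$. This shows that $\mathfrak l$ contains (17).

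The group $\Gamma$ has two orthogonal axes. The corresponding algebras (17) are two distinct root subalgebras $\mathfrak{su}(2)\subset\mathfrak{su}(3)$, and they generate $\mathfrak{su}(3)$. So $\dim\mathfrak l\ge8$, a contradiction. ∎

## 7. Deformation and proofs of the main results

Fix $\varepsilon$ so that Propositions 5.2 and 6.1 hold.

The classes $[G_\varepsilon]$ and $[\Omega_{t_*}]$ in $H^2(U_{t_*};\mathbb C)\cong\mathbb C^k$ both vanish on the $k-1$ exceptional curves. These curves are independent in homology, so the two classes are proportional. The first is nonzero by (9) and (12), and the second by (b). Multiply all $\Omega_t$ by one constant so that the two classes are equal.

**Proposition 7.1.** *For every $t$ near $t_*$ there is a solution on $B_t$ with $[G]|_{U_t}=c(t)[\Omega_t]$ and $c(t)>0$. Its connection $D$ has a parallel spinor and a holonomy algebra of dimension at least $8$. Moreover, $B_t$ has no nonzero holomorphic vector field.*

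*Proof.* Regard the $B_t$ as a smooth family of complex structures $J_t$ on $B_*$. Since $[\omega_\varepsilon]\cdot c_1(L)>0$, by (9) there is a unique class $\pi_t\in H^2(B_*;\mathbb C)$ that is orthogonal to $[\omega_\varepsilon]$ and restricts to $[\Omega_t]$. It depends continuously on $t$, and $\pi_{t_*}=[G_\varepsilon]$. Define $c(t)>0$ by
$$[\rho_\varepsilon]^2+c(t)^2\,\pi_t\cdot\bar\pi_t=0.$$
By (12) this is possible near $t_*$, and $c(t_*)=1$.

We have $H^0(K_{B_t})=0$: a holomorphic 2-form multiplied by $s^2$ is a holomorphic function vanishing on $C$. By Serre duality $H^{0,2}(B_t)=0$. So, for a smooth family of Hermitian metrics, the Dolbeault Laplacian $\Box_t$ is invertible on $(0,2)$-forms. For a closed real 2-form $\vartheta$ put
$$\Pi_t\vartheta=\vartheta-2\operatorname{Re}\,d\,\bar\partial_t^*\Box_t^{-1}\vartheta^{0,2}_t,$$
and extend $\Pi_t$ complex linearly. The form $\Pi_t\vartheta$ is cohomologous to $\vartheta$, has type $(1,1)$ for $J_t$, and depends continuously on $t$. It equals $\vartheta$ if $\vartheta$ already has type $(1,1)$.

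Define $\mathcal E^t$ as in §5.3, using $J_t$ and the following background forms:

- the Kähler form $\Pi_t\omega_\varepsilon$;
- the volume form $\mu_\varepsilon$ and its Ricci form for $J_t$;
- the form $\Pi_t\vartheta_t$, where $\vartheta_t$ is a continuous family of representatives of $c(t)\pi_t$ with $\vartheta_{t_*}=G_\varepsilon$.

The map $\mathcal E^t$ and its derivative depend continuously on $t$, and $\mathcal E^{t_*}=\mathcal E$. By Proposition 5.2 and the implicit function theorem, $\mathcal E^t$ has zeros that depend continuously on $t$ in $C^{4,1/2}$. Our choices of $\pi_t$ and $c(t)$ again force $\langle\gamma\rangle=\langle\phi\rangle=0$. So these zeros are smooth solutions of (2).

Theorem 3.1 gives the parallel spinor. The connections depend continuously on $t$ in $C^1$, so the dimension bound follows from (S) and Proposition 6.1. The last claim follows from Lemma 4.2 and upper semicontinuity of $\dim H^0(B_t,T^{1,0})$. ∎

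The circle bundle $\Sigma_t\to B_t$ has Euler class a nonzero multiple of $[\rho]$. So a multiple $\eta_1$ of a suitable connection form satisfies $d\eta_1=\rho$.

To identify the remaining bundles we use [GR, Theorem C]. It states that a circle bundle with primitive Euler class over a simply connected connected sum of products of two spheres, of dimension at least five, is again such a connected sum. Its Betti numbers are given by the Gysin sequence. In particular, such a bundle over $k(S^2\times S^3)$ is $N_k$, and such a bundle over $N_k$ is $M_k$.

### Proof of Theorem A

By (b), we can choose $t$ near $t_*$ so that the real and imaginary parts of $[\Omega_t]$ are rational and linearly independent. Take the solution of Proposition 7.1. By (9), the classes $[F_1],[F_2],[F_3]$ are independent on $B_t$, and $[F_2],[F_3]$ span a rational plane in $H^2(\Sigma_t;\mathbb R)$.

Choose a basis of the lattice of integral classes in this plane, and let $M\to\Sigma_t$ be the principal $T^2$-bundle with these Euler classes. The basis extends to a basis of $H^2(\Sigma_t;\mathbb Z)$. So $M$ is an iterated circle bundle with primitive Euler classes, and $M\cong M_k$.

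The Euler classes are represented by constant linear combinations of $F_2$ and $F_3$. Hence linear combinations of suitable connection forms give $\eta_2,\eta_3$ with $d\eta_a=F_a$. Thus $M$ is a total space with connected fibres.

Define $(g,H)$ by (4). Then $dH=0$, and $H\ne0$ because $\xi_1\lrcorner H=-\rho$. By Lemma 2.1 and Proposition 7.1, $\operatorname{Hol}(\nabla^+)$ is a subgroup of $G_2$ of dimension at least $8$. It is connected because $M$ is simply connected. The maximal subalgebras of the compact Lie algebra $\mathfrak g_2$ are $\mathfrak{su}(3)$, $\mathfrak{so}(4)$ and $\mathfrak{so}(3)$. So the holonomy group is $G_2$ or the stabilizer $SU(3)$ of a vector.

In the second case there is a nonzero real $\nabla^+$-parallel vector field. It descends to a $D$-parallel section of $V$. By (6), its $T^{1,0}$ component is a holomorphic vector field on $B_t$, and so vanishes. The section is real, so it has the form $\sum c_a\xi_a$. By (3), the $c_a$ are constant and $\sum c_aF_a=0$. This contradicts the independence of the $[F_a]$. Therefore $\operatorname{Hol}(\nabla^+)=G_2$. ∎

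### Proof of Theorem B

Choose $t$ near $t_*$ with $[\Omega_t]$ real and rational. Then $F_3$ is exact and anti-self-dual, so $F_3=0$. Let $N\to\Sigma_t$ be a circle bundle whose Euler class is primitive and proportional to $[F_2]$. Then $N\cong N_k$, and $N$ carries forms $\eta_1,\eta_2$ with $d\eta_a=F_a$.

The product $N\times\mathbb R$ is a total space, with $\eta_3$ the differential of the $\mathbb R$-coordinate. The data (4) split off the factor $\mathbb R$. So the holonomy of $\nabla^+$ on $N$ lies in the stabilizer of $\xi_3$ in $G_2$, which is $SU(3)$. It has dimension at least $8$, so it equals $SU(3)$.

Extend the horizontal complex structure by $J\xi_1=\xi_2$. This structure is integrable, because $d(\eta_1+i\eta_2)$ has type $(1,1)$. By Lemma 2.1, $\nabla^-$ preserves it, so $\nabla^-$ is the Bismut connection. Its torsion $-H$ is closed and nonzero, and its holonomy lies in $SU(2)$. Thus the Hermitian structure is BHE. ∎

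### Proof of Corollary C

(1) Let $\theta$ be the Lee form. On a compact strong $G_2$-manifold, $\lambda=\frac16(d\varphi,*\varphi)$ is constant, and there is a function $f$ with
$$\operatorname{Ric}^++\nabla^+df=0,\qquad\nabla^+(\theta-df)=0;$$
see [IS] and [KS]. The first equation is the soliton equation. Since the holonomy is $G_2$, the second gives $\theta=df$.

The torsion formula of [FI] is $H=-*d\varphi+*(\theta\wedge\varphi)+\lambda\varphi$. If $\lambda=0$, then $e^{-f}*H=-d(e^{-f}\varphi)$. Stokes' theorem would give $\int e^{-f}|H|^2=0$, which is false. So $\lambda\neq0$.

The remaining heterotic equations require the gauge connection $\mathcal A$ and the tangent connection $\Theta$ to be $G_2$-instantons with $dH=\frac{\alpha'}4(\operatorname{tr}F_{\mathcal A}^2-\operatorname{tr}R_\Theta^2)$. They hold for $\mathcal A=\Theta=\nabla^-$, by identity (1) and $dH=0$.

(2) By identity (1), $\nabla^-$ is an instanton, and it is not flat because $\nabla^+$ is not. If $\nabla^+$ were an instanton, then $\nabla^+H=0$ by [IPU, §5.4]. Holonomy $G_2$ would force $H$ to be a nonzero multiple of $\varphi$. But $H(\xi_1,\xi_2,\cdot)=0$ by (4), whereas $\varphi(\xi_1,\xi_2,\cdot)\ne0$.

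(3) The product with a circle has the same torsion and holonomy as $M_k$. Every compact strong $Spin(7)$-manifold with $H\ne0$ has a nonzero parallel vector field ([IP]; see [St, §3.3]), so its holonomy lies in $G_2$. ∎
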